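\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Monotone potentials in two dimensions]{All couplings localization at the spectral edges for two-dimensional quasiperiodic operators with monotone potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the operators
$$
(H(x)\psi)(n)=\sum_{|m-n|=1}\psi(m)+\lambda v(\{x+n\cdot\alpha\})\psi(n),\qquad n\in\Z^2,
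$$
with Lipschitz monotone $v$. For every $\lambda>0$ and every Diophantine $\alpha\in\R^2$, each edge of the spectrum has a neighborhood in which $H(x)$ is uniformly Anderson localized for all $x$, and the spectrum has infinitely many gaps. At small coupling, the two ends of the spectrum are localized for every $C^1$ function $v$ with $v(0)\ne v(1)$.
\end{abstract}
\maketitle

\section{Introduction}

A random potential, however weak, localizes the states near the ends of the spectrum in every dimension \cite{FS,Klopp}. In dimension two, a recent preprint \cite{OAI} obtains pure point spectrum at all energies for uniformly distributed disorder. Localization at the edges is caused by rare regions where the potential is atypically large or small. Quasiperiodic potentials have no such regions, and small regular ones behave in the opposite way: they have extended ground states \cite{Koz} and absolutely continuous spectrum \cite{Kr}. Accordingly, the multidimensional localization theorems for analytic potentials \cite{BGS,Bou} require large coupling.

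Jitomirskaya and Kachkovskiy \cite{JK} discovered that on $\Z$ a potential which is monotone on its period, and hence has a jump, produces localization at every coupling. Their theorem has since been extended to unbounded potentials \cite{Ka}, the sharp arithmetic regime \cite{JK2}, potentials with flat pieces and some non-monotone ones \cite{JLS}, and long-range hopping \cite{Cao}. All of this is one-dimensional. On $\Z^d$ with $d>1$, apart from the unbounded and explicitly solvable Maryland model \cite{FP,Sim}, the results for monotone potentials are perturbative. Localization for bounded Lipschitz monotone potentials was proved at large coupling by Cao, Shi and Zhang \cite{CSZ} and by Kachkovskiy, Parnovski and Shterenberg \cite{KPS2}. The most recent works \cite{CSW,KPS3} remain in that regime.

We show here that localization at all couplings also occurs in dimension two, at the edges of the spectrum. To our knowledge, this is the first proof of localization at small coupling for a bounded quasiperiodic potential on a multidimensional lattice that does not reduce to one dimension by separation of variables.

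To be specific, consider on $\ell^2(\Z^2)$ the family
\begin{equation}\label{H}
(H(x)\psi)(n)=\sum_{|m-n|=1}\psi(m)+\lambda v(\{x+n\cdot\alpha\})\psi(n),
\end{equation}
where $v\colon[0,1]\to\R$ belongs to the class of \cite{JK}: $v(0)=0$, $v(1)=1$, and
\begin{equation}\label{mono}
\gamma_-(y-x)\le v(y)-v(x)\le\gamma_+(y-x),\qquad 0\le x\le y\le1,
\end{equation}
with $\gamma_\pm>0$. The model case is $v(y)=y$. For all $\lambda>0$ and all Diophantine $\alpha$, we prove uniform localization, for every $x$, near the top and the bottom of the spectrum and near the endpoints of each gap. We also prove that there are always infinitely many gaps, which was known for large $\lambda$ \cite{KPS2}. Finally, at small coupling the jump alone is enough: the ends of the spectrum are localized for any $v\in C^1[0,1]$ with $v(0)\neq v(1)$.

The proof starts from a simple consequence of monotonicity. Deleting the sites whose phase lies within $\eta$ to the left of the jump moves an upper edge down by about $\eta$. These sites have density $\eta$, so in dimension $d$ they are about $\eta^{-1/d}$ apart. On the other hand, the Green's function at distance $\eta$ from an edge decays on the length $\eta^{-1/2}$. The two lengths are comparable exactly when $d=2$, and we show that this borderline case always ends in localization. If $\alpha$ is not badly approximable, then at some scale the deleted sites lie in widely separated stripes, and tunneling between the stripes is weak. If $\alpha$ is badly approximable, we use the fact that points have zero capacity in the plane to show that the stiffness of the edge vanishes. In both cases, Minkowski's theorem amplifies a large constant gain into an exponential one. This provides the initial scale for a short multiscale argument, in which level repulsion excludes all resonances.

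Several ingredients are borrowed. Level repulsion by monotonicity and rank one interlacing is the idea of \cite{JK}. Replacing monotonicity of $v$ by positivity of $v'$ in the relevant states is done, in dimension one, in \cite{JLS}. The link between gaps and eigenfunctions that do not vanish at the jump comes from \cite{KPS1,KPS2,KPS3}. We also use exponential weights as in \cite{Ag,CT}, correctors as in homogenization theory \cite{KV}, a logarithmic test function of Mermin--Wagner type \cite{MW}, and elimination of non-resonant sites in the spirit of \cite{FS}.

\section{Preliminaries: the hull and the localization formula}

Throughout, $v$ is Lipschitz on $[0,1]$, $|\cdot|$ is the Euclidean norm, and $\|t\|=\operatorname{dist}(t,\Z)$ for real $t$. The frequency is \emph{Diophantine}:
\begin{equation}\label{dio}
\|n\cdot\alpha\|\ge c_0|n|^{-\tau},\qquad n\in\Z^2\setminus\{0\},
\end{equation}
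for some $c_0>0$ and $\tau\ge2$. Constants $C,c>0$ may depend on $v,\alpha,\lambda$ and the edge under consideration, but not on the phase. We write $e_1,e_2$ for the coordinate vectors and $\one_n$ for the standard basis of $\ell^2(\Z^2)$. Functions on $\Z^2$ are identified with multiplication operators.

To allow both values of $v$ at the jump, we use the compact space
$$
\Omega=\{\omega\in[0,1]^{\Z^2}\colon \omega_n-\omega_0-n\cdot\alpha\in\Z\text{ for all }n\},
$$
on which the shifts $(T^n\omega)_m=\omega_{m+n}$ act minimally. Let $H_\omega$ be the operator with potential $\lambda v(\omega_n)$. Every $H(x)$ is of this form. By minimality, the spectrum $\Sigma$ of $H_\omega$ does not depend on $\omega$ and is purely essential.

An \emph{edge} is an endpoint of a component of $\R\setminus\Sigma$. It is an \emph{upper edge} if the component lies to its right. Replacing $(v(y),\omega_n,\alpha)$ by $(v(1-y),1-\omega_n,-\alpha)$ does not change the operator, and conjugation by $(-1)^{n_1+n_2}$ turns $-H_\omega$ into the operator with $-v$. Thus $\lambda-H_\omega$ is unitarily equivalent to an operator of the same kind with the function $1-v(1-y)$, and it suffices to study upper edges.

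A \emph{Weyl measure} at $\rho\in\Sigma$ is a probability measure $\nu$ on $\Omega$ such that
$$
\int f\,d\nu=\lim_{k\to\infty}\sum_n f(T^n\omega^k)|\phi_k(n)|^2,\qquad f\in C(\Omega),
$$
for some $\omega^k\in\Omega$ and unit vectors $\phi_k$ with $(H_{\omega^k}-\rho)\phi_k\to0$. Every such sequence has a subsequence that defines a Weyl measure.

For a real function $f$ on $\Z^2$, put
$$
\Gamma(f)(n)=\sum_{|m-n|\le2}|f(m)-f(n)|^2 .
$$
Let $Q$ be a real symmetric matrix whose entries are bounded by $K$ and vanish for $|n-m|>2$. For bounded $f$, the matrix $\frac12(f^2Q+Qf^2)-fQf$ has entries $\frac12(f(n)-f(m))^2Q(n,m)$. This gives the IMS localization formula \cite{CFKS}:
\begin{equation}\label{ims}
\pm\left(\tfrac12(f^2Q+Qf^2)-fQf\right)\le K\Gamma(f).
\end{equation}
Summing over a partition of unity $\sum f_i^2=1$ at scale $\ell$, we obtain
\begin{equation}\label{local}
Q\ge t\text{ on each disc of radius }\ell\quad\Longrightarrow\quad Q\ge t-CK\ell^{-2}.
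\end{equation}

We will use Shnol's theorem \cite{Ber}: the spectral measures of $H_\omega$ are carried by the set of $E$ for which $H_\omega\psi=E\psi$ has a nonzero polynomially bounded solution.

\section{Main results}

We say that \emph{uniform localization} holds on an interval $I$ if there are $C,\mu>0$ with the following property. For every $\omega\in\Omega$, the spectrum of $H_\omega$ in $I$ is pure point and simple, and each eigenfunction $\psi$ with eigenvalue in $I$ has a center $s\in\Z^2$ such that
\begin{equation}\label{ule}
|\psi(n)|\le C|\psi(s)|e^{-\mu|n-s|},\qquad n\in\Z^2.
\end{equation}

\begin{theorem}\label{main}
Let $\alpha\in\R^2$ be Diophantine, let $v$ satisfy \eqref{mono}, and let $\lambda>0$ be arbitrary. Then uniform localization holds in a neighborhood of every edge of $\Sigma$, in particular of $\min\Sigma$ and $\max\Sigma$.
\end{theorem}

\begin{theorem}\label{jump}
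Let $\alpha\in\R^2$ be Diophantine and let $v\in C^1[0,1]$, $v(0)\ne v(1)$. Uniform localization holds in neighborhoods of $\min\Sigma$ and $\max\Sigma$ in each of the following cases:
\begin{enumerate}
\item[(a)] $0<\lambda<\lambda_0$, where $\lambda_0=\lambda_0(v,\alpha)>0$;
\item[(b)] $v$ is monotone, possibly with flat pieces, and $\lambda>0$ is arbitrary.
\end{enumerate}
\end{theorem}

\begin{cor}
If $I$ is one of these neighborhoods, then
$$
\sup_{x,t}\left|\langle\one_n,e^{-itH(x)}\chi_I(H(x))\one_m\rangle\right|\le Ce^{-\mu|n-m|/2}.
$$
\end{cor}

Indeed, for each $s$ the numbers $|\psi(s)|^2$, taken over the normalized eigenfunctions, add up to at most $1$. By \eqref{ule}, the left-hand side is therefore at most $C\sum_se^{-\mu|n-s|-\mu|m-s|}$.

\begin{theorem}\label{gaps}
Under the assumptions of Theorem $\ref{main}$, both $\min\Sigma$ and $\max\Sigma$ are accumulation points of gaps of $\Sigma$.
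\end{theorem}

Theorems \ref{main} and \ref{jump} are special cases of one statement. Call an upper edge $\rho$ \emph{monotone} if there are $w\in C[0,1]$ and $\gamma,C_0>0$ such that $v'\ge w$ almost everywhere and
\begin{equation}\label{M}
w_\omega+C_0(H_\omega-\rho)^2\ge\gamma\quad\text{for all }\omega\in\Omega,\qquad\text{where }w_\omega(n)=w(\omega_n).
\end{equation}

\begin{theorem}\label{general}
If $\alpha\in\R^2$ is Diophantine, then uniform localization holds in a neighborhood of every monotone upper edge.
\end{theorem}

\begin{remark}
The analogy with \cite{JK} is not complete: we make no claim about energies far from the edges, and we do not estimate the size of the neighborhoods. Whether the middle of the spectrum is delocalized at small $\lambda$ is left open.
\end{remark}

\begin{remark}
Dimension two is used in an essential way in Section \ref{coord}. A disc of radius $\sqrt\delta$ has area comparable to $\delta$, and the sum in Lemma \ref{logsum} diverges logarithmically. Neither fact has an analogue for $d\ge3$.
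\end{remark}

Theorems \ref{main} and \ref{jump} are reduced to Theorem \ref{general} in Section \ref{rep}. The latter is proved in Sections \ref{rep}--\ref{loc}, and Theorem \ref{gaps} in Section \ref{gapsec}.

\section{Rational approximations of the frequency}

Consider the lattice of covolume one
$$
\Lambda=\{(q,\kappa)\colon q\in\Z,\ \kappa\in q\alpha+\Z^2\}\subset\R^3,
$$
and let $\kappa_q$ be a shortest vector of $q\alpha+\Z^2$. By \eqref{dio},
\begin{equation}\label{kappa}
|\kappa|\ge c_0q^{-\tau}\qquad\text{for }(q,\kappa)\in\Lambda,\ q\ge1.
\end{equation}
Minkowski's convex body theorem, applied to $[-N,N]\times\mathcal C$, gives the following.

\begin{lemma}\label{mink}
Let $\mathcal C$ be a convex symmetric subset of the open unit disc with $N\area\mathcal C>4$. Then there is a primitive $(q,\kappa)\in\Lambda$ with $1\le q\le N$ and $\kappa\in\mathcal C$.
\end{lemma}

\begin{lemma}\label{det}
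If $(q,\kappa),(q',\kappa')\in\Lambda$ are linearly independent, $q,q'\ge1$, and $|\kappa|,|\kappa'|\le1$, then $|\det(\kappa,\kappa')|\ge c_0(q+q')^{-\tau}$.
\end{lemma}
\begin{proof}
The vector $l=q\kappa'-q'\kappa$ is a nonzero element of $\Z^2$, and $\det(\kappa,\kappa')\equiv\det(\alpha,l)$ modulo $1$. Apply \eqref{dio}.
\end{proof}

\begin{lemma}\label{logsum}
For $R\ge M\ge11$, let $\mathcal D=\{q\colon1\le q\le R^2/6,\ |\kappa_q|\le M/R\}$. Then
$$
Z:=\sum_{q\in\mathcal D}|\kappa_q|^{-2}\ge\frac{R^2}{54}\ln\frac M{11}.
$$
\end{lemma}
\begin{proof}
Let $11/R\le s\le M/R$. Divide the torus into at most $9/s^2$ squares of side at most $s/2$. One of them contains at least $R^2s^2/54$ of the points $q\alpha$, $0\le q\le R^2/6$. Taking differences, we find at least $R^2s^2/108$ numbers $q\in\mathcal D$ with $|\kappa_q|\le s$. Integrate this bound against $2s^{-3}\,ds$.
\end{proof}

The frequency is called \emph{badly approximable} if $b_0:=\inf_{q\ge1}q|\kappa_q|^2>0$. The next proof uses an argument familiar from parametric geometry of numbers \cite{SS}.

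\begin{lemma}\label{scales}
Let $\alpha$ be badly approximable. For every $M\ge1$ there is $\zeta>0$ such that, for each unit vector $u\in\R^2$, there are arbitrarily large $R$ with
$$
|u\cdot\kappa_q|\ge\zeta/R\qquad\text{whenever}\quad1\le q\le R^2,\quad|\kappa_q|\le2M/R.
$$
\end{lemma}
\begin{proof}
Fix an integer $N>100M^2/b_0$ and put $\zeta=M/N^2$. To each primitive $(q,\kappa)\in\Lambda$ with $q\ge1$, associate the bounded open interval, possibly empty,
$$
\{R>0\colon q<2R^2,\ |\kappa|<3M/R,\ |u\cdot\kappa|<\zeta/R\}.
$$
Suppose that $R>5M$ belongs to the intervals of two different vectors. By Dirichlet's theorem, some nontrivial integer combination $(q'',\kappa'')$ of them, with coefficients bounded by $N$, satisfies $|u^\perp\cdot\kappa''|\le3M/(NR)$. Also $|u\cdot\kappa''|\le2M/(NR)$. Hence $|\kappa''|\le5M/(NR)<1$, so $q''\ne0$, and $|q''|\le4NR^2$. This gives $|q''||\kappa''|^2\le100M^2/N<b_0$, a contradiction.

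Thus the intervals are disjoint on $(5M,\infty)$. Disjoint bounded open intervals cannot cover a half-line, and any uncovered $R$ has the required property.
\end{proof}

\section{Monotonicity and level repulsion}\label{rep}

{\noindent\bf Reduction to Theorem \ref{general}.} Under \eqref{mono}, every upper edge is monotone with $w=\gamma=\gamma_-$. In Theorem \ref{jump}, the symmetries allow us to assume that $v(1)>v(0)$ and $\rho=\max\Sigma$. Take $w=v'$. If \eqref{M} fails for $\gamma=1/k$, $C_0=k$ and every $k$, then some Weyl measure has $\int v'(\omega_0)\,d\nu\le0$. We show that this is impossible.

In case (a), $\rho\ge4-\lambda\|v\|_\infty$. Hence the vectors defining $\nu$ satisfy
$$
\sum_{j=1,2}\|\phi_k(\cdot+e_j)-\phi_k\|^2\le2\lambda\|v\|_\infty+o(1),
$$
and $|\int f\circ T^{e_1}d\nu-\int f\,d\nu|\le3(\lambda\|v\|_\infty)^{1/2}\|f\|_\infty$. By equidistribution, there is $\ell$ such that $\frac1\ell\sum_{j<\ell}v'(\omega_{je_1})\ge\frac12(v(1)-v(0))$ for all $\omega$. Therefore $\int v'(\omega_0)\,d\nu>0$ once $\ell\sqrt\lambda$ is small.

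In case (b), add a constant so that $v\ge0$. Replacing $\phi_k$ by $|\phi_k|$ does not increase the nonnegative form $\rho-H_{\omega^k}$, so we may assume $\phi_k\ge0$. Then $\phi_k(\cdot\pm e_j)\le H_{\omega^k}\phi_k=\rho\phi_k+o(1)$, with the error measured in $\ell^2$. It follows that the support of $\nu$ is shift invariant, and so equals $\Omega$. Since $v'\ge0$ and $v'\not\equiv0$, the integral is positive.\qed

\medskip
From now until the end of Section \ref{loc}, $\rho$ is a monotone upper edge. Fix $g>0$ with $(\rho,\rho+2g)\cap\Sigma=\varnothing$ and put
$$
P(t)=(\rho-t)(\rho+g-t),\qquad Q_\omega=P(H_\omega).
$$
Let $K$ bound the entries of all $Q_\omega$. By the spectral theorem,
\begin{equation}\label{Qpos}
Q_\omega\ge\tfrac12(H_\omega-\rho)^2\ge0.
\end{equation}
The sites just before the jump form the set $S_\eta(\omega)=\{n\colon\omega_n\ge1-\eta\}$.

\begin{lemma}\label{lift}
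There are $c_*,\eta_0>0$ with the following property. For $0<\eta\le\eta_0$ and $\omega\in\Omega$, there are $\omega'\in\Omega$ and a Schr\"odinger operator $\hat H$, whose potential is bounded by $C$ and equals that of $H_\omega$ outside $S_\eta(\omega)$, such that
\begin{equation}\label{hat}
P(\hat H)\ge\tfrac12Q_{\omega'}+c_*\eta.
\end{equation}
In particular,
\begin{equation}\label{cap}
\langle\phi,Q_\omega\phi\rangle\ge c_*\eta\|\phi\|^2\qquad\text{if }\phi=0\text{ on }S_\eta(\omega).
\end{equation}
\end{lemma}
\begin{proof}
Take $\omega'$ with $\omega_0'\equiv\omega_0+\eta$. Outside $S_\eta(\omega)$ we have $\omega_n'=\omega_n+\eta$, and there we set $D(n)=\lambda(v(\omega'_n)-v(\omega_n))$. On $S_\eta(\omega)$ set $D(n)=\lambda\eta w(\omega_n')$. Let $\hat H=H_{\omega'}-D$. Then $|D|\le C\eta$ and, for small $\eta$, \eqref{M} and \eqref{Qpos} give
$$
D\ge\lambda\eta\left(w_{\omega'}-\tfrac14\gamma\right)\ge\lambda\eta\left(\tfrac34\gamma-2C_0Q_{\omega'}\right).
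$$
With $B=\rho-H_{\omega'}$, we have $P(\hat H)=Q_{\omega'}+BD+DB+gD+D^2$ and
$$
BD+DB\ge-\tfrac18B^2-8D^2\ge-\tfrac14Q_{\omega'}-C\eta^2.
$$
This proves \eqref{hat} with $c_*=g\lambda\gamma/2$. If $\phi$ vanishes on $S_\eta(\omega)$, then $H_\omega\phi=\hat H\phi$. Hence $\langle\phi,Q_\omega\phi\rangle=\langle\phi,P(\hat H)\phi\rangle$, which gives \eqref{cap}.
\end{proof}

{\noindent\bf Periodic approximants.} For primitive $(q,q\alpha-k)\in\Lambda$ with $q\ge1$, and $0\le y\le1/q$, define on $\ell^2(\Z/q\Z)$
$$
(H_q(y)\phi)(j)=\sum_{|n|=1}\phi(j+n\cdot k)+\lambda v(y+j/q)\phi(j),\qquad0\le j<q.
$$
Let $E_1(y)\le\dots\le E_q(y)$ be its eigenvalues. After the shift $j\mapsto j+1$, the operator $H_q(1/q)$ differs from $H_q(0)$ only in the potential at $j=0$. By interlacing,
\begin{equation}\label{inter}
E_i(1/q)\le E_{i+1}(0).
\end{equation}

\begin{lemma}\label{repulsion}
There are $\ep_*,b>0$ such that the following holds for all large $L$, uniformly in $\omega\in\Omega$ and $|E-\rho|\le\ep_*$. There is no two-dimensional space of functions, supported in one disc of radius $L$, on which $\|(H_\omega-E)\phi\|\le L^{-b}\|\phi\|$.
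\end{lemma}
\begin{proof}
By Lemma \ref{mink}, choose a primitive $(q,q\alpha-k)$ with $1\le q\le L^{2\tau+4}$ and $|q\alpha-k|\le2L^{-\tau-2}$. As $L\to\infty$, we have $q\to\infty$ and $k/q\to\alpha$.

We first transfer \eqref{M} to $H_q(y)$. Lift this operator to a periodic operator on $\Z^2$ through $n\mapsto n\cdot k$. As $L\to\infty$, all limit points of the lifted phase sequences and of their translates belong to $\Omega$. So the lift satisfies \eqref{M} up to $o(1)$ on discs of any fixed radius. By \eqref{local}, it satisfies \eqref{M} with $\gamma/2$ for large $L$. By Floquet theory, so does $H_q(y)$.

Define $\ep_*$ by $9C_0\ep_*^2=\gamma/4$. For almost every $y$, the derivative $E_i'(y)$ is the expectation of $\lambda v'$ in a normalized eigenvector. Hence $E_i'(y)\ge\lambda\gamma/4$ if $|E_i(y)-\rho|\le3\ep_*$. Each $E_i$ varies by $O(1/q)$. Thus, if $E_i(y)$ and $E_{i+1}(y)$ are within $2\ep_*$ of $\rho$, then \eqref{inter} gives
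\begin{equation}\label{spacing}
E_{i+1}(y)-E_i(y)\ge\bigl(E_{i+1}(y)-E_{i+1}(0)\bigr)+\bigl(E_i(1/q)-E_i(y)\bigr)\ge\frac{\lambda\gamma}{4q}.
\end{equation}

Now let $n^*$ minimize $\|\omega_n\|$ over the given disc. Write $\omega_{n^*}=y+j^*/q$ with $0\le y\le1/q$ and $0\le j^*<q$. Let $j(n)\in\{0,\dots,q-1\}$ be the residue of $j^*+(n-n^*)\cdot k$. For $0<|n|\le4L$ we have
$$
|n\cdot(\alpha-k/q)|\le\theta:=8L^{-\tau-1}/q,\qquad\|n\cdot\alpha\|>4\theta.
$$
Therefore $j(\cdot)$ is injective on the concentric disc of radius $L+1$. Moreover, $\|\omega_n\|>2\theta$ at the sites $n\ne n^*$ of the given disc, so $|y+j(n)/q-\omega_n|\le\theta$ on that disc.

Let $b=2\tau+5$. The map $j$ would carry a space as in the statement to a two-dimensional space on which $\|(H_q(y)-E)\phi\|\le(L^{-b}+C\theta)\|\phi\|$. Since $L^{-b}+C\theta=o(1/q)$, this contradicts \eqref{spacing}.
\end{proof}

\section{Coordinates of small energy}\label{coord}

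For $0<\delta\le1$, let $\B(\delta)$ be the set of $p\in\R^2$ such that for every $\omega\in\Omega$ there is $X\colon\Z^2\to\R$ with
\begin{equation}\label{B}
\sup_n|X(n)-p\cdot n|\le1,\qquad\Gamma(X)\le Q_\omega+\delta.
\end{equation}
Thus $X$ is a corrected linear function that is nearly constant wherever the states close to $\rho$ live. The following is the heart of the paper.

\begin{theorem}\label{key}
For every $N$ there are arbitrarily small $r>0$ such that $\B(r^N)$ contains the disc $\{|p|\le r\}$.
\end{theorem}

The set $\B(\delta)$ is convex and symmetric, and it increases with $\delta$. Since $Q_\omega\ge0$ and $\Gamma(p\cdot n)=14|p|^2$,
\begin{equation}\label{Bprop}
\theta\B(\delta)\subset\B(\theta^2\delta)\quad(0<\theta\le1),\qquad\{|p|\le\sqrt\delta/4\}\subset\B(\delta).
\end{equation}
Testing \eqref{B} on $\one_n$ gives
\begin{equation}\label{incr}
|X(n)-X(m)|\le K_1:=\sqrt{K+1}\qquad\text{for }|n-m|\le2.
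\end{equation}
In particular, the sets $\B(\delta)$ are uniformly bounded. Put
$$
a(\delta)=\delta^{-1}\area\B(\delta)\ge\pi/16.
$$
We will show that $a(\delta)$ is unbounded, and that once it is large it grows like a power of $1/\delta$.

\begin{lemma}\label{stripe}
There are $c_1,A_0,\delta_0>0$ such that, if $\delta\le\delta_0$, $A\ge A_0$, $(q,\kappa)\in\Lambda$ and $1\le q\le c_1/\delta$, then
$$
A\kappa\in\B(\delta)\quad\Longrightarrow\quad\kappa\in\B(e^{-c_1A}\delta).
$$
\end{lemma}
\begin{proof}
Fix $\omega$ and write $Q=Q_\omega$, $\eta=\delta/c_*$, $S=S_\eta(\omega)$. Take $X$ as in \eqref{B} for $p=A\kappa$, and put $W=\Gamma(X)$ and $Y=q\omega_0+X/A$. Then $Y(n)\equiv q\omega_n$ modulo $1$, up to an error at most $1/A$. If $c_1\le c_*/16$ and $A\ge16$, it follows that $S$ lies in the stripes $\|Y\|\le1/8$. By \eqref{cap}, $W\le2Q$ on functions vanishing on $S$.

For a small $\beta>0$, define
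$$
d(t)=\min\{(\|t\|-\tfrac18)_+,\tfrac18\},\qquad\ep=\tfrac12e^{-\beta A/8},\qquad f=\ep\,(e^{\beta Ad(Y)}-1),
$$
and $h=\sqrt{1-f^2}$. Then $0\le f\le\frac12$ and $f=0$ on $S$. For large $A$, we have $f\ge\frac14$ where $\|Y\|\ge\frac14$. By \eqref{incr},
$$
\Gamma(h)\le\Gamma(f)\le2\beta^2e^{2\beta K_1}W(f^2+\ep^2).
$$
Fix $\beta$ with $4K\beta^2e^{2\beta K_1}\le\frac14$. Then \eqref{ims} yields
$$
Q\ge fQf+hQh-2K\Gamma(f)\ge\tfrac12Wf^2-\tfrac14W(f^2+\ep^2).
$$
Since $W\le Q+\delta$, we conclude that
\begin{equation}\label{agmon}
Wf^2\le4Q+\ep^2W\le5Q+\ep^2\delta.
\end{equation}

Let $F$ be the continuous function with $F(t+1)=F(t)+1$ that vanishes on $[-\frac38,\frac38]$ and has slope $4$ on $[\frac38,\frac58]$. Put $X'=F(Y)-q\omega_0$. Then $|X'(n)-\kappa\cdot n|\le1$. If $\Gamma(X')(n)\ne0$, then $\|Y(n)\|\ge\frac38-K_1/A\ge\frac14$, so $16f(n)^2\ge1$. By \eqref{agmon}, for $A\ge36$,
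$$
\Gamma(X')\le256A^{-2}Wf^2\le Q+e^{-\beta A/4}\delta.
$$
It remains to take $c_1\le\beta/4$.
\end{proof}

\begin{lemma}\label{gain}
There is $A_1$ with the following property. Let $\delta$ and $(q,\kappa)$ be as in Lemma $\ref{stripe}$, and let $2A_*\kappa\in\B(\delta)$ with $A_*\ge A_1$. Then $a(\delta')\ge(\delta/\delta')^{1/3}a(\delta)$ for some $\delta'\le e^{-c_1A_*}\delta$.
\end{lemma}
\begin{proof}
Put $A=\frac12\sup\{t\colon t\kappa\in\B(\delta)\}\ge A_*$, $\theta=e^{-c_1A/2}$ and $\delta'=\theta^2\delta$. Let $h$ be the supremum of the distances from points of $\B(\delta)$ to the line $\R\kappa$. Among parallel chords of a symmetric convex set the central one is longest, so $\area\B(\delta)\le8A|\kappa|h$. By Lemma \ref{stripe} and \eqref{Bprop}, $\B(\delta')$ contains $\pm\kappa$ and $\theta\B(\delta)$. Hence its area is at least $2|\kappa|\theta h$. For large $A$ this gives $a(\delta')\ge a(\delta)/(4A\theta)\ge\theta^{-2/3}a(\delta)$.
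\end{proof}

To treat badly approximable frequencies, we pass to measures on $\Omega$. For $f\in C(\Omega)$, write $\nabla f=(f\circ T^{e_1}-f,\,f\circ T^{e_2}-f)$. Let $\mathcal M$ be the compact convex set of probability measures $\nu$ such that
\begin{align}
\int f\circ T^{\pm e_j}\,d\nu&\le2\int f\,d\nu&&\text{if }f\ge0,\label{P1}\\
\eta\int f^2\,d\nu&\le C_1\int|\nabla f|^2\,d\nu&&\text{if }f=0\text{ on }\{\omega_0\ge1-\eta\}.\label{P2}
\end{align}
Here $f$ is real and continuous, $0<\eta\le\eta_0$, and $C_1$ is fixed by the next lemma.

\begin{lemma}\label{weyl}
If $C_1$ is large enough, then for every Weyl measure $\nu_0$ at $\rho$,
$$
\nu=\tfrac19\sum_n2^{-|n_1|-|n_2|}\,T^n_*\nu_0\in\mathcal M.
$$
\end{lemma}
\begin{proof}
Property \eqref{P1} is clear. Let $f$ be as in \eqref{P2}. Apply \eqref{cap} to the function $f(T^n\omega^k)\phi_k(n)$, and use \eqref{ims} together with $Q_{\omega^k}\phi_k\to0$. In the limit,
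$$
c_*\eta\int f^2\,d\nu_0\le K\sum_{|m|\le2}\int|f\circ T^m-f|^2\,d\nu_0\le C\int|\nabla f|^2\,d\nu.
$$
Young's inequality gives $\sum_{j\in\Z}2^{-|j|}|h(j)-h(0)|^2\le C\sum_{j\in\Z}2^{-|j|}|h(j+1)-h(j)|^2$ for bounded $h$. Applying it in each coordinate to $n\mapsto f(T^n\omega)$ and integrating, we get $\int f^2d\nu\le2\int f^2d\nu_0+C\int|\nabla f|^2d\nu$. This proves \eqref{P2}.
\end{proof}

The infimum in the next lemma is the stiffness of $\nu$ in the direction $e_1$. If it were positive, a part of $\nu$ would look like Lebesgue measure on large scales, and this is incompatible with \eqref{P2} in two dimensions.

\begin{lemma}\label{stiff}
If $\alpha$ is badly approximable and $\nu\in\mathcal M$, then
$$
\inf_{\chi\in C(\Omega)}\int|e_1+\nabla\chi|^2\,d\nu=0.
$$
\end{lemma}
\begin{proof}
By \eqref{P1}, $\nabla$ extends to a bounded operator $L^2(\nu)\to L^2(\nu)^2$. Its kernel consists of the invariant functions. Let $J$ be the projection of the constant field $e_1$ onto $(\operatorname{ran}\nabla)^\perp$. The infimum equals $\|J\|^2$; suppose that it is positive. Let $\bar J$ be the componentwise projection of $J$ onto $\ker\nabla$. Since $\int\bar J_1\,d\nu=\int J_1\,d\nu=\|J\|^2$, we have $\bar J\ne0$.

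We will choose a large $M$, then $\zeta$ from Lemma \ref{scales}, and then a small $\ep$. Given $\ep$, there are a unit vector $u$ and an invariant set $\Omega'$ of positive measure on which $|\bar J|$ is bounded below and $|\bar J/|\bar J|-u|\le\ep$. Let $\nu'$ be the normalized restriction of $\nu$ to $\Omega'$. It satisfies \eqref{P2}: apply \eqref{P2} to $fh_k$, where the $h_k$ are continuous and converge to $\one_{\Omega'}$ in $L^2(\nu)$.

\emph{Step 1: Fourier coefficients of $\nu'$.} Put $\hat\nu'(q)=\int e^{2\pi iq\omega_0}d\nu'$ and
$$
f_q=\frac{\one_{\Omega'}}{\nu(\Omega')|\bar J|}\,e^{2\pi iq\omega_0}.
$$
These functions are uniformly bounded, and $\nabla f_q=(2\pi i\kappa_q+O(|\kappa_q|^2))f_q$. From $\int J\cdot\nabla f_q\,d\nu=0$ we get $\int f_q\,\kappa_q\cdot J\,d\nu=O(|\kappa_q|^2)$. The components of $J-\bar J$ lie in the closure of $\operatorname{ran}\nabla^*$, so $\int f_q(J-\bar J)\,d\nu\to0$ as $\kappa_q\to0$. Hence $\int f_q\,\kappa_q\cdot\bar J\,d\nu=o(|\kappa_q|)$, which implies
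$$
|u\cdot\kappa_q|\,|\hat\nu'(q)|\le2\ep|\kappa_q|\qquad\text{for all sufficiently small }|\kappa_q|.
$$
Take a large $R$ from Lemma \ref{scales}. Then
\begin{equation}\label{flat}
|\hat\nu'(q)|\le4M\ep/\zeta\qquad\text{if}\quad1\le|q|\le R^2,\quad|\kappa_q|\le2M/R.
\end{equation}

\emph{Step 2: a test function.} With $\mathcal D$ and $Z$ from Lemma \ref{logsum}, let
$$
\Phi(\omega)=\frac2Z\sum_{q\in\mathcal D}\frac{\cos2\pi q\omega_0}{|\kappa_q|^2}.
$$
Since $q\le R^2/6$ on $\mathcal D$, we have $\Phi\ge1$ for $\omega_0\ge1-R^{-2}$. Also $|\kappa_q|^{-2}\le R^2/b_0$ on $\mathcal D$. With respect to Lebesgue measure in $\omega_0$, Parseval's identity gives
$$
\int\Phi^2\le\frac{2R^2}{b_0Z},\qquad\int|\nabla\Phi|^2\le\frac{8\pi^2}Z.
$$
Both $\Phi^2$ and $R^2|\nabla\Phi|^2$ are trigonometric polynomials whose nonzero frequencies lie in the range of \eqref{flat}. The absolute values of their coefficients add up to at most $CM^2$. By Lemma \ref{logsum},
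$$
\int\Phi^2\,d\nu'+R^2\int|\nabla\Phi|^2\,d\nu'\le\frac C{\ln(M/11)}+\frac{CM^3\ep}\zeta.
$$
The choice of $M$ and then of $\ep$ makes the right-hand side as small as we wish. But \eqref{P2}, applied with $f=(1-\Phi)_+$ and $\eta=R^{-2}$, gives
$$
1-\|\Phi\|_{L^2(\nu')}\le\|f\|_{L^2(\nu')}\le\sqrt{C_1}\,R\,\|\nabla\Phi\|_{L^2(\nu')}.
$$
This is a contradiction.
\end{proof}

\begin{prop}\label{unb}
$\limsup_{\delta\to0}a(\delta)=\infty$.
\end{prop}
\begin{proof}
Suppose first that $q|\kappa_q|^2\to0$ along a sequence. Put $\delta=c_1/q$ and $A_*=\sqrt\delta/(8|\kappa_q|)\to\infty$. By \eqref{Bprop}, $2A_*\kappa_q\in\B(\delta)$. Lemma \ref{gain} gives $\delta'<\delta$ with $a(\delta')\ge e^{c_1A_*/3}\pi/16$.

Otherwise $\alpha$ is badly approximable. The integral in Lemma \ref{stiff} is affine in $\nu$, convex in $\chi$, and continuous in both. Since $\mathcal M$ is compact and convex, the minimax theorem \cite{Sion} allows us to exchange $\inf_\chi$ and $\max_\nu$. Thus a single $\chi$ makes this integral arbitrarily small for all $\nu\in\mathcal M$.

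Put $X_\omega(n)=n_1+\chi(T^n\omega)$. Then $\Gamma(X_\omega)(n)=W(T^n\omega)$ with $W\in C(\Omega)$. In the notation of Lemma \ref{weyl}, $\int W\,d\nu_0\le C\int|e_1+\nabla\chi|^2d\nu$. So, given $\ep>0$, we can choose $\chi$ with $\int W\,d\nu_0<\ep$ for every Weyl measure at $\rho$. We claim that, for all small $t>0$,
$$
t\,\Gamma(X_\omega)\le Q_\omega+\ep t\qquad\text{for all }\omega.
$$
If not, there are $t_k\to0$, phases $\omega^k$ and unit vectors $\phi_k$ with
$$
0\le\langle\phi_k,Q_{\omega^k}\phi_k\rangle<t_k\bigl(\langle\phi_k,\Gamma(X_{\omega^k})\phi_k\rangle-\ep\bigr).
$$
By \eqref{Qpos}, they produce a Weyl measure with $\int W\,d\nu_0\ge\ep$, which is impossible.

Hence $\sqrt t\,e_1\in\B(\ep t)$ for small $t$. Together with \eqref{Bprop}, this gives $a(\ep t)\ge1/(2\sqrt\ep)$.
\end{proof}

{\noindent\bf Proof of Theorem \ref{key}.} Suppose that $\delta\le\delta_0$ and that $a(\delta)$ exceeds a large constant. Lemma \ref{mink}, applied to $(2A_1)^{-1}\B(\delta)$ with $N=c_1/\delta$, provides a vector to which Lemma \ref{gain} applies. The resulting $a(\delta')$ is larger than $a(\delta)$, so the step can be repeated. Starting from Proposition \ref{unb}, we obtain $\delta_j\to0$ with $a(\delta_j)\ge c\,\delta_j^{-1/3}$.

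Let $\delta=\delta_j$ with $j$ large, and put $A=\delta^{-1/9}$ and $\delta_*=e^{-c_1A}$. By Lemma \ref{mink}, there is a primitive $(q,\kappa)$ with $1\le q\le c_1/\delta$ and $A\kappa\in\B(\delta)$. By Lemma \ref{stripe} and \eqref{kappa},
$$
\kappa\in\B(\delta_*),\qquad\delta^{\tau+1}\le|\kappa|<1.
$$

We need a second direction. Let $\tilde\delta=\delta^{2\tau+4}>\delta_*$, and let $\mathcal C$ be the convex hull of $\pm\kappa$ and the disc of radius $\tilde\delta^{1/2}/4$. Then
$$
\mathcal C\subset\B(\tilde\delta),\qquad\mathcal C\subset\{|p|\le|\kappa|\},\qquad\area\mathcal C\ge\tilde\delta/(2\delta).
$$
Lemma \ref{mink} gives $(q',\kappa')$ with $1\le q'\le c_1/\tilde\delta$ and $A\kappa'\in\mathcal C$. By Lemma \ref{stripe}, $\kappa'\in\B(\delta_*)$.

Since $(q,\kappa)$ is primitive and $0<|\kappa'|<|\kappa|$, the two lattice vectors are independent. Lemma \ref{det} gives $|\det(\kappa,\kappa')|\ge\delta^{C}$. The convex hull of $\pm\kappa,\pm\kappa'$ lies in $\B(\delta_*)$ and contains the disc of radius $r=\delta^C/2$. Finally, for any given exponent $N$ we have $\delta_*=\exp(-c_1\delta^{-1/9})\le r^N$ when $j$ is large.\qed

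\section{Localization}\label{loc}

Take a sufficiently small $r$ from Theorem \ref{key} with $N=2\tau+2$. Put $\eta=r^{2\tau+1}$ and $I=[\rho-c\eta,\rho+c\eta]$, with $c$ small. Fix $\omega\in\Omega$ and $E\in I$, and write $H=H_\omega$ and $S_0=S_\eta(\omega)$. By \eqref{dio}, distinct points of $S_0$ are at least $r^{-2}$ apart. Let $\hat H$ and $\omega'$ be as in Lemma \ref{lift}. All smallness conditions on $r$ below are independent of $\omega$ and $E$.

\begin{lemma}\label{green}
The resolvent $G=(\hat H-E)^{-1}$ exists, and there are $C,\beta>0$, independent of $r$, such that
$$
|G(n,m)|\le C\eta^{-1}e^{-\beta r|n-m|}.
$$
\end{lemma}
\begin{proof}
Let $|p|=r$, and take $X$ as in \eqref{B} for $\omega'$ and $\delta=r^N=r\eta$. By \eqref{hat},
$$
P_E:=(E-\hat H)(2\rho+g-E-\hat H)=P(\hat H)+(E-\rho)(\rho+g-E)\ge\tfrac12\Gamma(X)+\tfrac12c_*\eta.
$$
The real part of $e^{\beta X}P_Ee^{-\beta X}$ has entries $\cosh(\beta(X(n)-X(m)))P_E(n,m)$. By \eqref{incr}, it differs from $P_E$ by at most $C\beta^2\Gamma(X)$. For a small fixed $\beta$, it is therefore at least $c_*\eta/2$. Inverting on finite boxes and passing to the limit, we get
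$$
|P_E^{-1}(n,m)|\le\frac2{c_*\eta}\,e^{-\beta(X(n)-X(m))}.
$$
Choose $p$ in the direction of $n-m$, and use $G=(\hat H+E-2\rho-g)P_E^{-1}$.
\end{proof}

For matrices with rows and columns indexed by subsets of $\Z^2$, we use the submultiplicative norm
$$
\|M\|_\mu=\sup_m\sum_n|M(n,m)|e^{\mu|n-m|}.
$$
Matrices of finite norm act on polynomially bounded vectors, and this action is associative. With $b$ from Lemma \ref{repulsion}, set
$$
\mu_k=\tfrac14\beta r(1+2^{-k}),\qquad\ep_k=\exp(-2^kr^{-1/2}),\qquad L_k=\ep_k^{-1/(4b)}.
$$
Lemma \ref{green} gives $\|G\|_{\mu_0}\le r^{-2\tau-4}$. For small $r$ and all $k\ge0$,
\begin{equation}\label{small}
4r^{-2\tau-4}e^{-\mu_kL_k}\le\ep_k,\qquad2e^{-(\mu_k-\mu_{k+1})L_k}\le\ep_k,\qquad\prod_j(1+2\ep_j^{1/2})\le2.
\end{equation}

\begin{lemma}\label{ind}
There are sets $S_0\supset S_1\supset\dots$ and matrices $\Psi_k$, with rows in $\Z^2$ and columns in $S_k$, such that:
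\begin{enumerate}
\item[(i)] the rows of $F_k=(H-E)\Psi_k$ vanish outside $S_k$, and its off-diagonal part has norm $\|\cdot\|_{\mu_k}$ at most $\ep_k$;
\item[(ii)] the $S_k\times S_k$ block of $(\hat H-E)\Psi_k$ is the identity;
\item[(iii)] $\|\Psi_k\|_{\mu_k}\le r^{-2\tau-4}\prod_{j<k}(1+2\ep_j^{1/2})$;
\item[(iv)] every polynomially bounded solution of $H\psi=E\psi$ equals $\Psi_k(h|_{S_k})$, where $h=(\hat H-H)\psi$;
\item[(v)] for $k\ge1$, distinct points of $S_k$ are more than $L_{k-1}$ apart.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Psi_0$ consist of the columns of $G$ indexed by $S_0$. The difference $H-\hat H$ is a bounded potential supported on $S_0$. This gives (ii), (iv) and the first part of (i). The bound in (i) follows from Lemma \ref{green} and the separation of $S_0$.

Assume the statement for $k$, and write $F=F_k$. Define
$$
S'=S_{k+1}=\{s\in S_k\colon|F(s,s)|\le\ep_k^{1/2}\},\qquad S''=S_k\setminus S'.
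$$
By a Neumann series, the block $F_{S''S''}$ has an inverse with $\|F_{S''S''}^{-1}\|_{\mu_k}\le2\ep_k^{-1/2}$. Put
$$
U=-F_{S''S''}^{-1}F_{S''S'},\qquad\Psi_{k+1}=\Psi_k|_{S'}+\Psi_k|_{S''}\,U,
$$
where the restrictions refer to columns. Then $\|U\|_{\mu_k}\le2\ep_k^{1/2}$, and (ii) and (iii) follow. For a solution as in (iv), we have $F(h|_{S_k})=(H-E)\psi=0$. Hence $h|_{S''}=U(h|_{S'})$, which proves (iv). The rows of $F_{k+1}$ in $S''$ vanish by the choice of $U$. The remaining block is $F_{S'S'}+F_{S'S''}U$, whose off-diagonal part has $\mu_k$-norm at most $2\ep_k$.

To prove (v), suppose that $s\ne s'$ belong to $S'$ and $|s-s'|\le L_k$. Let $\phi=t\Psi_k(\cdot,s)+t'\Psi_k(\cdot,s')$ with $|t|^2+|t'|^2=1$. By (i) and (ii),
$$
\|(H-E)\phi\|\le4\ep_k^{1/2},\qquad\|\phi\|\ge\|\hat H-E\|^{-1}\ge c.
$$
By (iii) and \eqref{small}, truncating $\phi$ to the disc of radius $2L_k$ about $s$ changes it by at most $\ep_k$. The truncated functions form a two-dimensional space on which
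$$
\|(H-E)\phi\|\le C\ep_k^{1/2}\|\phi\|\le(2L_k)^{-b}\|\phi\|.
$$
This contradicts Lemma \ref{repulsion}, so (v) holds.

By (v) and \eqref{small}, the off-diagonal part of $F_{k+1}$ has $\mu_{k+1}$-norm at most $2\ep_ke^{-(\mu_k-\mu_{k+1})L_k}\le\ep_k^2=\ep_{k+1}$. This completes (i).
\end{proof}

{\noindent\bf Proof of Theorem \ref{general}.} Let $\psi$ be a polynomially bounded solution of $H\psi=E\psi$, and let $\mu=\beta r/4$. By (iii) and (iv), for every $k$,
$$
|\psi(n)|\le Cr^{-2\tau-4}\sum_{s\in S_k}|\psi(s)|e^{-\mu|n-s|}.
$$
By dominated convergence, the same holds with the sum taken over $\bigcap_kS_k$. By (v), this set has at most one point. If it is empty, then $\psi=0$. If it is $\{s\}$, then $\psi$ satisfies \eqref{ule} with constants independent of $\omega$ and $E$. In that case $\psi$ is determined by $\psi(s)$, so $E$ has multiplicity at most one. Shnol's theorem now shows that the spectrum in $I$ is pure point.\qed

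\section{Proof of Theorem \ref{gaps}: infinitely many gaps}\label{gapsec}

By symmetry, we consider only $\rho=\max\Sigma$. Let $H^+$ be the operator $H_\omega$ with $\omega_0=1$. Let $\sigma$ be its spectral measure at $\one_0$, and put $\mathcal G(z)=\int(t-z)^{-1}d\sigma(t)$. Let $\mathcal N$ be the density of states measure, that is, the average over $x$ of the spectral measures of $H(x)$ at $\one_0$. We show that $\sigma$ has atoms accumulating at $\rho$ from below, and that each atom close to $\rho$ is the left endpoint of a gap.

\emph{Step 1: $\sigma((\rho-\ep,\rho))>0$ for every $\ep>0$.} Let $H^\circ$ be the restriction of $H^+$ to $\Z^2\setminus\{0\}$. Let $\sigma^\circ$ be its spectral measure at the indicator $\phi$ of the four neighbors of $0$. Then
\begin{equation}\label{schur}
\frac1{\mathcal G(z)}=\lambda-z+\int\frac{d\sigma^\circ(t)}{z-t}.
\end{equation}
The top of the spectrum of $H^\circ$ is $\rho$, since $\Sigma$ is purely essential. The entries of $H^\circ$ are nonnegative, and each $\one_n$ is dominated pointwise by some $(H^\circ)^k\phi$. Comparing the growth of $\langle\one_n,e^{tH^\circ}\one_n\rangle$ with that of $\int s^{2k}e^{ts}d\sigma^\circ(s)$, we see that $\rho\in\operatorname{supp}\sigma^\circ$.

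If the claim failed, $\mathcal G$ would be meromorphic near $\rho$. By \eqref{schur}, $\rho$ would then be an atom of $\sigma^\circ$, and $1/\mathcal G(z)\to+\infty$ as $z\downarrow\rho$. This is impossible, because $\mathcal G(z)<0$ for $z>\rho$. By Theorem \ref{main}, $\sigma$ therefore has atoms $E_*<\rho$ arbitrarily close to $\rho$.

\emph{Step 2: a bound by the spectral shift function.} For the approximants $H_q(y)$, condition \eqref{mono} gives $E_i'\ge\lambda\gamma_-$. By \eqref{inter}, the intervals $[E_i(0),E_i(1/q)]$ do not overlap. Let $\xi_q$ be the indicator of their union. For continuous $f\ge0$ and $\operatorname{Im}z>0$,
\begin{gather*}
\lambda\gamma_-\int_0^{1/q}\tr f(H_q(y))\,dy\le\int f\xi_q\,dt,\\
\exp\left(-\int\frac{\xi_q(t)\,dt}{t-z}\right)=\frac{\det(H_q(0)-z)}{\det(H_q(1/q)-z)}=1-\lambda\mathcal G_q(z),
\end{gather*}
where $\mathcal G_q$ is the diagonal Green's function of $H_q(1/q)$ at the site with phase $1$. As $k/q\to\alpha$, convergence of moments shows that $\mathcal G_q\to\mathcal G$ and that the integral of the trace tends to $\int f\,d\mathcal N$. A weak limit $\xi$ of the $\xi_q$ satisfies $0\le\xi\le1$ and
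\begin{equation}\label{ssf}
\lambda\gamma_-\,d\mathcal N\le\xi\,dt,\qquad\pi\xi(t)=-\arg(1-\lambda\mathcal G(t+i0))\quad\text{for a.e. }t.
\end{equation}

\emph{Step 3: the density of states to the right of an atom.} Fix an atom $E_*$ in the interior of the interval $I$ of Section \ref{loc}, and let $\sigma'$ be $\sigma$ with this atom removed. Let $\ep$ be small and $L=\frac12\ep^{-1/b}$. Any other eigenfunction of $H^+$ with eigenvalue within $\ep$ of $E_*$ has its center outside the disc $|s|\le L/2$. Otherwise, truncating the two eigenfunctions to $|n|\le L$ would contradict Lemma \ref{repulsion}. By \eqref{ule},
$$
\sigma'([E_*-\ep,E_*+\ep])\le C\sum_{|s|>L/2}e^{-2\mu|s|}=O(\ep^N)\qquad\text{for every }N.
$$

Let $E_*<t<E_*+\ep$. The part of $\sigma'$ outside $[E_*-2\ep,E_*+2\ep]$ contributes to $\mathcal G(t+i0)$ a real number bounded independently of $\ep$. The part inside is atomic, so its contribution is real almost everywhere. By Boole's equality, that contribution exceeds $1$ in absolute value only on a set of measure $O(\ep^N)$. The atom itself contributes at most $-\sigma(\{E_*\})/\ep$. Hence $\mathcal G(t+i0)<0$, and so $\xi(t)=0$, outside a set of measure $O(\ep^N)$. By \eqref{ssf},
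\begin{equation}\label{upper}
\mathcal N((E_*,E_*+\ep))=O(\ep^N)\qquad\text{for every }N.
\end{equation}

\emph{Step 4: a lower bound on the spectrum.} Let $E\in\Sigma$. By \eqref{local}, applied to $(H_\omega-E)^2$, there is a unit vector $\phi$ supported in a disc of radius $C/\ep$ with $\|(H_\omega-E)\phi\|\le\ep/4$. By \eqref{dio}, the phases on this disc can be shifted by up to $c\ep^\tau$, in at least one direction, without crossing the jump. Thus $\|(H(x)-E)\phi\|\le\ep/2$ for all $x$ in an interval of length $c\ep^\tau$. For these $x$, the spectral projection of $H(x)$ onto $[E-\ep,E+\ep]$ has trace at least $3/4$ on the disc. Integrating in $x$, we obtain
\begin{equation}\label{lower}
\mathcal N([E-\ep,E+\ep])\ge c\ep^{\tau+2}.
\end{equation}

If $E_*+2\ep\in\Sigma$ for arbitrarily small $\ep>0$, then \eqref{lower} contradicts \eqref{upper}. So $E_*$ is the left endpoint of a gap. By Step 1, these gaps accumulate at $\rho$.\qed

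\end{document}
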